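# Connected subspace arrangements in ℙⁿ are cut out by n − 1 equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over an algebraically closed field of any characteristic, every connected positive-dimensional union of linear subspaces of ℙⁿ is the zero set of n − 1 forms. In particular, every connected union of lines is a set-theoretic complete intersection. This settles the polygon problem of Barile and Terai in characteristic zero and determines the arithmetic rank of every squarefree monomial ideal whose quotient has depth at most two. We also find the least number of equations of C × ℙᵇ for every smooth plane curve C of positive genus. Over $\overline{\mathbb F}_p$, we reduce the general "n − 1 equations" problem to irreducible curves.

## 1. Introduction

Throughout, K is an algebraically closed field. For a closed set X ⊂ ℙⁿ, let ara_h(X) be the least number of forms whose zero set is X. A *curve* is a closed set of pure dimension one. It is a *set-theoretic complete intersection* (s.t.c.i.) if ara_h(X) = n − 1. For an ideal I, ara(I) is the least number of elements generating I up to radical.

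### Previous results

Eisenbud and Evans [EE], extending Kneser [Kn], proved that ara_h(X) ≤ n for every nonempty X. The zero set of n − 1 forms is always connected and of positive dimension. The converse is a long-standing problem; see [Va, §1].

**Question.** Is every connected closed set of positive dimension in ℙⁿ the zero set of n − 1 forms?

This is open even for curves in ℙ³ [HP]. For unions of linear subspaces, cohomology gives lower bounds [Ly, Ya, TV]. Matching upper bounds were known for special families, such as generalized trees (Morales; see [BT1]) and star configurations [To].

A basic test case is the cycle of v coordinate lines in ℙ^{v−1}, defined by the Stanley–Reisner ideal of a v-gon. It was known to be an s.t.c.i. for v ≤ 6 [Ba]. Barile and Terai stated the general case as an open problem in [BT1], and solved it in positive characteristic in [BT2].

For a smooth plane curve C of positive genus, the equality ara_h(C × ℙ¹) = 4 in ℙ⁵ was known for cubics [SW], for Fermat curves (Song; see [Va]), and more generally for curves with a total flex [Va].

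### New results

The Question is trivial for n ≤ 2, so assume n ≥ 3.

**Theorem A.** Every connected finite union of linear subspaces of ℙⁿ of positive dimension is the zero set of n − 1 forms. In particular, every connected union of lines in ℙⁿ is an s.t.c.i.

The main step is the following.

**Theorem B.** Let X ⊂ ℙⁿ be an s.t.c.i. curve, and let C be an irreducible curve meeting X. Then X ∪ C is an s.t.c.i. in each of these cases:

- (a) C is a line;
- (b) $K=\overline{\mathbb F}_p$ and C is an s.t.c.i.

**Corollary C.** Let I be a squarefree monomial ideal in a polynomial ring R over K, with depth R/I ≤ 2. Then ara(I) = pd R/I. In particular, the Stanley–Reisner ideal of every connected one-dimensional complex, including every polygon, is a set-theoretic complete intersection in every characteristic.

The depth bound is sharp. In characteristic other than 2, the six-vertex triangulation of ℝℙ² has depth 3, projective dimension 3 and arithmetic rank 4 [Ya].

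**Theorem D.** Let C ⊂ ℙᵃ, a ≥ 2, be an irreducible s.t.c.i. curve, for example any irreducible plane curve. Let b ≥ 1 and n = ab + a + b. The Segre product C × ℙᵇ ⊂ ℙⁿ satisfies ara_h(C × ℙᵇ) ≤ n − 1. Equality holds if C is smooth of positive genus.

**Theorem E.** Let $K=\overline{\mathbb F}_p$. If every irreducible curve in ℙⁿ is an s.t.c.i., then the Question has a positive answer in ℙⁿ.

The Question for irreducible curves is not settled here. I recall the case of lines in ℙ³ being attributed to N. Mohan Kumar, although I know no written source. I claim no priority for that special case, and do not use it.

### Method

A construction resembling Lemma 1 appears in the work of Batavia, Pandey and Walther [BPW]. They study a residual intersection by adjoining a linear space and controlling the equations of the union with a determinantal identity (§3 there). They also specialize the coefficient matrix of a residual intersection so that its minors reduce to pure powers (§5 there).

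Our Lemma 1 chooses a coefficient matrix whose determinant is a pure power, so that a *prescribed* set appears as the residual to a complete intersection. The union then needs no additional equation.

This requires equations of a special shape. We obtain that shape from a Euclidean algorithm in which equations may be raised to powers. The use of projection from a point goes back to [Kn, EE]. Our moves are modelled on elementary operations on unimodular rows, as in the Mennicke–Newman lemma. The perturbation in Lemma 2 is a variant of the one in [Ba, BT1].

## 2. Two gluing lemmas

Put R = K[x₀, …, xₙ].

**Lemma 1.** Let x, q, g₁, g₂ ∈ R be forms of positive degree with $q\in\sqrt{(g_1,g_2)}$. Then V(x, q) ∪ V(g₁, g₂) is the zero set of two forms.

*Proof.* After taking powers, all four forms have the same degree e. Write $q^M=\alpha g_1+\beta g_2$ with M ≥ 2 and α, β of degree (M − 1)e. Put

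$$F_1=x^{2M-2}g_1-\beta q^M,\qquad F_2=x^{2M-2}g_2+\alpha q^M .$$

These forms have degree (2M − 1)e and vanish on V(x, q) ∪ V(g₁, g₂). Moreover

$$g_1F_2-g_2F_1=q^{2M}.$$

At a common zero of F₁ and F₂ we therefore have q = 0, and then xg₁ = xg₂ = 0. ∎

The coefficient matrix of (F₁, F₂) with respect to (g₁, g₂) is $x^{2M-2}\,\mathrm{Id}+(-\beta,\alpha)^{\mathsf T}(\alpha,\beta)$. The second summand is nilpotent, so the determinant is a power of x.

**Lemma 2.** Let $X=V(q_1,\dots,q_s,x)$, and let $P\subset V(q_1,\dots,q_s)$ be closed and reduced. Suppose that the conormal sheaf of P ∖ X in ℙⁿ is generated by s global sections. Then X ∪ P is the zero set of s + 1 forms.

*Proof.* We may assume that x and the qᵢ have the same degree. The set P ∖ X = P ∩ D(x) is closed in the affine variety D(x) = Spec A. Let 𝔞 ⊂ A be its ideal, and choose $\gamma_1,\dots,\gamma_s\in\mathfrak a$ generating 𝔞/𝔞².

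For large l ≥ 2, each $x^l\gamma_i$ is a form divisible by x. Put $q_i'=q_i^l+x^l\gamma_i$. Then V(q′, x) = X.

The functions $q_i'/x^l$ are congruent to γᵢ modulo 𝔞². By Nakayama's lemma they generate 𝔞 near each point of P ∖ X. Hence V(q′) ∩ D(x) is the disjoint union of P ∖ X and a closed subset Z of D(x).

Choose ε ∈ A equal to 0 on P ∖ X and to 1 on Z. For large j, $x'=x^j\varepsilon$ is a form divisible by x. The set V(q′, x′) meets V(x) in X and meets D(x) in P ∖ X. So it equals X ∪ P. ∎

## 3. Moves

Let S be a standard graded K-algebra. A *row* is a tuple $u=(u_1,\dots,u_r)$ of homogeneous elements of specified positive degrees. Zero entries are allowed. A *move* either permutes the entries or replaces one entry uᵢ by

$$u_i^k+\sum_{j\ne i}s_ju_j,\qquad k\ge1,$$

where all terms have degree k deg uᵢ. We call the sⱼ *multipliers*. Write u ⇝ v if finitely many moves transform u into v.

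Moves preserve the zero set V(u) ⊂ Proj S. They also lift along a graded surjection R → S, by lifting the multipliers. Thus we may restrict the equations of X ⊂ ℙⁿ to a subscheme, perform moves there, and lift the result to new equations of X.

**Lemma 3 (exchange).** Fix an index i. Put T = V(u) and J = (uⱼ : j ≠ i), and let Z be the scheme Proj(S/J) ∖ T. Let w be a form of positive degree vanishing on T. Suppose that a power of w and a power of uᵢ, of equal degree, agree on Z. Then one move replaces uᵢ by a power of w.

The hypothesis on powers holds in these cases:

- (i) Z is empty. Here w = 0 is allowed.
- (ii) $K=\overline{\mathbb F}_p$, Z is finite, and w has no zero on Z.

*Proof.* Replacing w by a power, assume that $\delta=w-u_i^k$ vanishes on Z. Work in S/J. Since Z is the open set D(uᵢ), a power of uᵢ kills δ. Since $w\in\sqrt{(u_i)}$, a power of w also kills δ. Hence, for large l,

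$$w^l-u_i^{kl}=\delta\sum_{j=0}^{l-1}w^ju_i^{k(l-1-j)}=0\quad\text{in }S/J.$$

This gives the required move.

Case (i) is clear. In case (ii), $w^{\deg u_i}/u_i^{\deg w}$ is a unit in a finite-dimensional $\overline{\mathbb F}_p$-algebra, so it has finite order. ∎

**Lemma 4 (general position).** Let $f,h_1,\dots,h_c$ be entries of a row with no common zero on a locally closed set Y ⊂ Proj S. Let D be a large common multiple of their degrees. Perform the moves

$$h_j'=h_j^{D/\deg h_j}+s_jf$$

with general multipliers sⱼ. Then:

1. V(h′) ∩ Y lies in D(f) and has dimension at most dim Y − c. It is empty if this number is negative.
2. Let λ ∈ {1, 2}. Fix in advance an algebraic family of length-λ subschemes of D(f), of dimension less than λc. Then the scheme V(h′) contains no member of the family.

*Proof.* A common zero of f and h′ is a common zero of f and h, which gives the inclusion in (1). The sheaf 𝒪(D − deg f) is very ample. So containing a given length-λ subscheme of D(f) imposes λc independent affine-linear conditions on $(s_1,\dots,s_c)$. Both assertions follow by counting dimensions in the incidence variety. ∎

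**Lemma 5 (Euclidean algorithm).** Let $L\subset\mathbb P^N$ be a finite union of lines through a point o. Let (f, h) be a row of forms vanishing at o. Then (f, h) ⇝ (f′, h′) with h′ vanishing on L.

*Proof.* We treat the lines one at a time, without permuting entries. Write the coordinate ring of the current line as K[y, t], with o = V(y).

The lines of L project from o to distinct points. So some form vanishes on the other lines and restricts to a power $y^c$ on the current one. A multiplier divisible by $y^c$ therefore lifts to a multiplier vanishing on the other lines. On those lines the lifted move only raises an entry to a power, which preserves the vanishing already achieved. It thus suffices to work in K[y, t], with multipliers divisible by $y^c$.

If h = 0 we are done. If f = 0 ≠ h, use

$$(0,h)\to(h^k,h)\to(h^k,\;h^{2k}-h^k\cdot h^k)=(h^k,0),$$

where k is a large multiple of deg f. The multipliers are divisible by $y^c$ because y divides h.

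Now suppose that f and h are nonzero. Let τ be the product of their distinct common linear factors, so y divides τ. For a nonzero form g, write $g=g_\tau g^\circ$, where $g_\tau$ divides a power of τ and $g^\circ$ is coprime to τ. Put $\nu(g)=\deg g^\circ$.

*Claim.* One allowed move replaces f by a form w with w = 0 or ν(w) < ν(h).

If ν(h) = 0, then $y^ch$ divides a power of f, and we take w = 0.

Otherwise put ν = ν(h). Choose M with $y^ch_\tau\mid\tau^M$. Choose k ≥ M so large that

$$j=k\deg f-M\deg\tau-(\nu-1)\ge0 .$$

The polynomial $h^\circ(1,t)$ has degree ν, and τ(1, t) is invertible modulo it. So there is a form ρ of degree ν − 1 such that

$$w:=\tau^My^j\rho\equiv f^k\pmod{h^\circ}.$$

The difference $w-f^k$ is also divisible by $y^ch_\tau$, which is coprime to $h^\circ$. Hence $w=f^k+sh$ with $y^c\mid s$. Finally, w = 0 or ν(w) ≤ deg ρ < ν. This proves the claim.

Apply the claim alternately to the two entries. As long as both are nonzero, τ is unchanged, because moves preserve common zeros. The successive values of ν strictly decrease. So one entry eventually becomes zero, and that case was treated above. ∎

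## 4. A normal form

**Proposition 6.** Let u be a row of N + 1 forms on $\mathbb P^N$, N ≥ 1, and put T = V(u).

- (a) If T is a nonempty finite subset of a line ℓ, then $u\rightsquigarrow(a_1,\dots,a_{N-1},x,0)$ with $V(a_1,\dots,a_{N-1})=\ell$.
- (b) If T is a hypersurface V(m), then u can be moved to a row with a zero entry.

*Proof.* Choose o ∈ T. In case (a) put m = 1. In case (b) let ℓ be any line through o. In both cases

$$V(m)\subset T\subset V(m)\cup\ell .$$

Choose coordinates $y_1,\dots,y_N,t$ with $o=V(y_1,\dots,y_N)$ and $\ell=V(y_1,\dots,y_{N-1})$. Put $B=K[y_1,\dots,y_N]$ and $\mathfrak p=(y_1,\dots,y_{N-1})B$. Let $\pi:\mathbb P^N\setminus\{o\}\to\operatorname{Proj}B$ be the projection.

**Step 1: replacing N − 1 entries.** For i = 1, …, N − 1, we replace uᵢ by $m^{k_i}b_i$. Here kᵢ ≥ 1, bᵢ ∈ 𝔭 is a form, and (b₁, …, bᵢ) has height i.

Suppose this has been done for the indices below i. Put c = N − i + 1, so c ≥ 2. The cone $V(b_1,\dots,b_{i-1})\subset\mathbb P^N$ has dimension c. Let Y be this cone with T removed. The entries $u_i,\dots,u_{N+1}$ have no common zero on Y.

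Apply Lemma 4 with f = uᵢ to the c entries following uᵢ. The scheme Z = V(uⱼ : j ≠ i) ∖ T is supported in Y, and we can arrange three properties:

- Z is finite.
- Z is disjoint from ℓ, since dim ℓ < c.
- Z contains no length-two subscheme of a line through o. Indeed, such a line lies in the cone, so these subschemes form a family of dimension at most (c − 1) + 2 < 2c.

By the third property, π is injective on the points and on the tangent spaces of Z. So π embeds Z as a closed subscheme of Proj B. By the second property, the image does not contain the point V(𝔭).

Forms of large degree in B can be prescribed arbitrarily on a finite subscheme of Proj B. Also, m is invertible on Z. So for large k there is a form b ∈ 𝔭 with

$$mb=u_i^k\quad\text{on }Z.$$

Each component of $V(b_1,\dots,b_{i-1})\subset\operatorname{Proj}B$ has dimension c − 1 ≥ 1. By also prescribing a nonzero value at one further point of each component, we ensure that $(b_1,\dots,b_{i-1},b)$ has height i.

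The form mb vanishes on T. Lemma 3 therefore replaces uᵢ by a power of mb, which completes the induction.

**Step 2: producing a zero entry.** The set $L=V(b_1,\dots,b_{N-1})$ is a finite union of lines through o, one of which is ℓ. By Lemma 5, we can move the last two entries to (x, h) with h vanishing on L.

The zero set of the first N entries now lies in V(m) ∪ (L ∩ V(x)), which is contained in T. By Lemma 3(i), we can replace h by 0. This proves (b), and also (a) when N = 1.

**Step 3: removing the extra lines in case (a).** Assume N ≥ 2. The row is now (b, x, 0), where $b=(b_1,\dots,b_{N-1})$.

Call a tuple of N − 1 forms in 𝔭 *admissible* if it generates an ideal of height N − 1. Its zero set in $\mathbb P^N$ is a finite union of lines through o that contains ℓ.

There is a chain of admissible tuples from b to $(y_1,\dots,y_{N-1})$ in which consecutive tuples differ in one entry. To construct it, successively choose forms cⱼ ∈ 𝔭 outside the minimal primes of

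$$(c_1,\dots,c_{j-1},b_{j+1},\dots,b_{N-1})\quad\text{and}\quad(c_1,\dots,c_{j-1},y_{j+1},\dots,y_{N-1}).$$

These primes have height N − 2, so homogeneous prime avoidance applies. Both end tuples are then joined to $(c_1,\dots,c_{N-1})$.

Let L* be the union of the zero sets of all tuples in the chain. Choose forms as follows:

- e ∈ B vanishes on every line of L* other than ℓ, but not identically on ℓ;
- e′ ∈ 𝔭 vanishes identically on none of those other lines;
- τ cuts out T on ℓ.

Put $z=(e\tau)^\alpha+(e')^\beta$, with positive exponents making the degrees equal. On ℓ its zero set is T. On every other line of L* its only zero is o. So V(b′, z) = T for every tuple b′ in the chain.

We now use Lemma 3(i) repeatedly, omitting powers of entries from the notation. First,

$$(b,x,0)\rightsquigarrow(b,x,z)\rightsquigarrow(b,z,0).$$

Next, if consecutive tuples b′ and b″ differ in entry i, then

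$$(b',z,0)\rightsquigarrow(b',z,b_i'')\rightsquigarrow(b'',z,0).$$

At the end of the chain, the first N − 1 entries are powers of $y_1,\dots,y_{N-1}$. ∎

## 5. Proof of Theorem B

We may assume C ⊄ X, so T = X ∩ C is finite and nonempty. Put N = n − 2, and write $X=V(u_1,\dots,u_{N+1})$.

Choose n − 1 equations for C of a common degree, linear in case (a). They define a morphism $X\setminus C\to\mathbb P^{n-2}$ whose image has dimension at most one. Two general linear forms have no common zero on that image. After a linear change of the equations, we may therefore write

$$C=V(v_1,\dots,v_{N-1},g_1,g_2),$$

where Λ = V(g₁, g₂) satisfies Λ ∩ X = T.

*Claim.* On Λ, the row u can be moved to $(a_1,\dots,a_{N-1},x,0)$ with $V(a_1,\dots,a_{N-1})=C$.

In case (a), $\Lambda\cong\mathbb P^N$, and the claim is Proposition 6(a).

In case (b), we first find a form $v_N$ with $C\cap V(v_N)=T$. Take an effective Cartier divisor E on C with support T. Every line bundle of degree zero on C is torsion, since Pic⁰(C) is a group scheme of finite type over $\overline{\mathbb F}_p$. So a multiple of E is the zero divisor of a section of some $\mathcal O_C(d)$. A large power of this section lifts to the required form $v_N$.

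The equations of C form a regular sequence. Hence $\Lambda\cap V(v_1,\dots,v_i)$ has dimension N − i for 0 ≤ i ≤ N, and it equals T for i = N.

Working on Λ, we replace uᵢ by a power of vᵢ for i = 1, …, N in turn. At step i, put $Y=(\Lambda\cap V(v_1,\dots,v_{i-1}))\setminus T$. Apply Lemma 4 with f = uᵢ to the c = N − i + 1 later entries. We have dim Y ≤ c and dim(Y ∩ V(vᵢ)) < c. So V(uⱼ : j ≠ i) ∖ T becomes finite and disjoint from V(vᵢ), and Lemma 3(ii) makes the replacement. After step N, Lemma 3(i) replaces the last entry by 0. This proves the claim.

Lifting the moves to R gives

$$X=V(a_1,\dots,a_{N-1},x,q),\qquad q\in(g_1,g_2),\qquad V(a)\cap\Lambda=C.$$

With F₁ and F₂ from Lemma 1,

$$V(a,F_1,F_2)=V(a)\cap\bigl(V(x,q)\cup\Lambda\bigr)=X\cup C.$$

This uses N + 1 = n − 1 forms. ∎

## 6. Adjoining sets of higher dimension

**Proposition 7.** Let X ⊂ ℙⁿ be the zero set of n − 1 forms. Let P be a reduced closed set of pure dimension at least two such that:

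- P ∩ X = P ∩ V(m) for a form m of positive degree;
- the conormal sheaf of P ∖ X is generated by n − 2 global sections.

Assume that dim P ≤ n − 3, or that P is a linear subspace, or that $K=\overline{\mathbb F}_p$. Then X ∪ P is the zero set of n − 1 forms.

*Proof.* The cases P ⊂ X and P = ℙⁿ are trivial. If P is a hypersurface, multiply each equation of X by its equation. So assume P ⊄ X and dim P ≤ n − 2.

Restrict the equations of X to P. We first move this row so that one entry is a power of m.

- Suppose dim P ≤ n − 3. Apply Lemma 4 with Y = P ∖ X and c = n − 2. Then n − 2 of the entries have no common zero on P ∖ X, and Lemma 3(i) applies to the remaining entry.
- Suppose P is linear of dimension n − 2. Proposition 6(b) produces a zero entry, and Lemma 3(i) applies to it.
- Suppose $K=\overline{\mathbb F}_p$. By Lemma 4, we can arrange that n − 2 of the entries have finitely many common zeros on P ∖ X. The form m vanishes at none of them, so Lemma 3(ii) applies.

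Lemma 3(i) now replaces all the other entries by 0. Lifting the moves gives $X=V(q_1,\dots,q_{n-2},x)$ with every qᵢ vanishing on P. Apply Lemma 2. ∎

### Proof of Theorem A

Let X ≠ ℙⁿ be the given union. All its components have positive dimension. Choose a finite set of hyperplanes with empty intersection such that each component of X is an intersection of some of them. Call a nonempty intersection of these hyperplanes a *flat*.

A flat P of positive dimension contains a flat of codimension one in P. Every proper subflat of P lies in such a flat. In particular, every flat contains a zero-dimensional flat.

We show by induction on dim P ≥ 1 that the one-dimensional flats in P have connected union, and that this union contains all zero-dimensional flats of P. This is clear if dim P = 1. If dim P ≥ 2, any two codimension-one subflats meet, and so share a zero-dimensional flat. The inductive hypothesis for these subflats gives the assertion for P.

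Two components of X that meet also share a zero-dimensional flat. So the one-dimensional flats in X have connected union. Order them so that each meets the union of its predecessors. By Theorem B(a), their union is the zero set of n − 1 forms.

Now adjoin the flats of dimension at least two contained in X, one at a time, in order of increasing dimension. When P is adjoined, it meets the previous union exactly in the union of its proper subflats. This is a nonempty finite union of hyperplanes of P. On its complement, the conormal sheaf $\mathcal O_P(-1)^{\oplus(n-\dim P)}$ is free of rank at most n − 2. So Proposition 7 applies at every step, and the final union is X. ∎

### Proof of Corollary C

Let R have n + 1 variables. Lyubeznik [Ly] proved that ara(I) ≥ pd R/I for every squarefree monomial ideal. By the Auslander–Buchsbaum formula, pd R/I = n + 1 − depth R/I. It remains to prove the upper bound.

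- In depth 0, I is generated by the n + 1 variables.
- In depth 1, V(I) ⊂ ℙⁿ is nonempty, so ara(I) ≤ n by [EE].
- In depth 2, V(I) has positive dimension and is connected by Hartshorne's theorem [Ha]. So ara(I) ≤ n − 1 by Theorem A, or trivially if n ≤ 2.

The Stanley–Reisner ring of a connected one-dimensional complex is Cohen–Macaulay of dimension two. In that case ara(I) = pd R/I = ht I. ∎

### Proof of Theorem D

Use coordinates $z_0,\dots,z_a$ on ℙᵃ, with z₀ not identically zero on C. Use coordinates $t_0,\dots,t_b$ on ℙᵇ, and put $\mathbb P^j=V(t_{j+1},\dots,t_b)$.

Choose a form f(z), divisible by z₀, such that C° = C ∖ V(f) is nonempty and smooth with free conormal sheaf in ℙᵃ. Let Γ = C ∩ V(f), a finite set. Put

$$X_j=(C\times\mathbb P^j)\cup(\Gamma\times\mathbb P^b),\qquad 0\le j\le b.$$

The curve C × ℙ⁰ is an s.t.c.i. in a linear subspace of ℙⁿ, and hence in ℙⁿ. The sets {γ} × ℙᵇ, for γ ∈ Γ, are disjoint linear subspaces. Each meets this curve in one of its coordinate points. Adjoin all their coordinate lines by Theorem B(a). Then adjoin their larger coordinate subspaces by Proposition 7, as in the proof of Theorem A. This gives ara_h(X₀) ≤ n − 1.

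For 1 ≤ j ≤ b, let $P=C\times\mathbb P^j$. Then

$$P\cap X_{j-1}=P\cap V\bigl(f(z)\,t_j^{\deg f}\bigr),$$

and $f(z)\,t_j^{\deg f}$ is a form in the Segre coordinates.

We have $P\setminus X_{j-1}=C^\circ\times\mathbb A^j$. In the affine chart $z_0t_j\ne0$, the Segre variety ℙᵃ × ℙᵇ is the graph of a polynomial map on $\mathbb A^a\times\mathbb A^b$. So the conormal sheaf of $C^\circ\times\mathbb A^j$ is the pullback of that of C° plus a free sheaf. It is therefore free, of rank n − j − 1 ≤ n − 2.

Finally, dim P ≤ b + 1 ≤ n − 3. Proposition 7 and induction give ara_h(Xⱼ) ≤ n − 1 for all j, and $X_b=C\times\mathbb P^b$.

For the lower bound, let C be smooth of positive genus and put U = ℙⁿ ∖ (C × ℙᵇ). By [Va, §2.2], the étale cohomological dimension of U satisfies

$$2n-2\le\operatorname{\acute ecd}(U)\le n+\operatorname{ara}_h(C\times\mathbb P^b)-1 .$$

Hence ara_h(C × ℙᵇ) ≥ n − 1. ∎

### Proof of Theorem E

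Let X ≠ ℙⁿ be connected of dimension d ≥ 1. We use induction on d. If d = 1, order the components so that each meets the union of its predecessors, and apply Theorem B(b).

Suppose d ≥ 2. Let P be the union of the d-dimensional components, and X′ the union of the others. Choose a form m of positive degree such that P ∖ V(m) is dense in P, disjoint from X′, and smooth with free conormal sheaf. That sheaf has rank n − d ≤ n − 2.

Put X″ = X′ ∪ (P ∩ V(m)). It has dimension d − 1 and contains all intersections of distinct components of X. A hypersurface section of an irreducible projective variety of dimension at least two is connected. So X″ is connected, and by induction it is the zero set of n − 1 forms.

Since P ∩ X″ = P ∩ V(m), Proposition 7 shows that X = X″ ∪ P is the zero set of n − 1 forms. ∎
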